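\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\TT}{\mathsf T}
\newcommand{\oo}{\mathcal O}
\newcommand{\xx}{\mathcal X}
\newcommand{\zz}{\mathcal Z}
\newcommand{\sss}{\mathcal S}
\newcommand{\aaa}{\mathcal A}
\newcommand{\ii}{\mathcal I}
\newcommand{\vv}{\mathcal V}
\newcommand{\sn}{\mathfrak S_n}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\rhom}{R\mathcal{H}om}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

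\title[Punctual Hilbert schemes of log Calabi-Yau fourfolds]{Virtual classes of punctual Hilbert schemes of logarithmic Calabi-Yau fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the zero-dimensional Donaldson-Thomas invariants of all logarithmic Calabi-Yau fourfolds. This proves a conjecture of X.~Liu, which extends the Cao-Kool conjecture. We construct the required orientations, and we also prove Nekrasov's $K$-theoretic formula on every quasi-projective Calabi-Yau fourfold with a volume-preserving torus action whose fixed locus is proper. Both formulae come from a universal expression for the virtual class in families.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to compute the zero-dimensional Donaldson-Thomas invariants of Calabi-Yau fourfolds, compact or not, with or without a normal crossing boundary.
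\par\medskip
Let $X$ be a smooth projective complex fourfold with trivial canonical bundle. Once an orientation is chosen, the punctual Hilbert scheme $X^{[n]}$ carries a virtual class of dimension $n$, constructed by Oh and Thomas \cite{OT}. A line bundle $L$ on $X$ defines a tautological bundle $L^{[n]}$ of rank $n$. Cao and Kool \cite{CK} conjectured that the virtual degrees of the classes $c_n(L^{[n]})$ are the coefficients of a power of $M(-q)$, where $M(q)=\prod_{n\ge1}(1-q^n)^{-n}$ is the MacMahon function. Park \cite{Pa} proved this when $L$ has a smooth connected divisor. Bojko \cite{Bo} extended the result to arbitrary line bundles by a wall-crossing formula, since established in \cite{BKLT}.
\par\medskip
Now let $(X,D)$ be a \emph{logarithmic Calabi-Yau fourfold}: $X$ is smooth and quasi-projective, $D$ is a reduced simple normal crossing divisor, possibly empty, and $K_X(D)$ is trivialized by a form $\Omega$. Let $\TT$ be a torus acting on $(X,D)$ and preserving $\Omega$, such that $X^{\TT}$ is proper. The torus may be trivial, and the action need not be faithful. Integrals and Euler characteristics are then defined by localization. Building on the work of Cao, Zhao and Zhou \cite{CZZ} for smooth $D$, Liu \cite{Liu2} constructed virtual classes on the logarithmic Hilbert schemes $\Hilb^n(X|D)$ of Maulik and Ranganathan \cite{MR}, under the assumption that they can be oriented. Our main result is Conjecture 1.12 of \cite{Liu2}.
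\par\bigskip
\noindent\textbf{Theorem 1.}
\textit{Let $(X,D)$ and $\TT$ be as above. Then $\Hilb^n(X|D)$ has a canonical orientation for every $n$, and for any equivariant line bundle $L$ on $X$,}
\[
\sum_{n=0}^{\infty}q^n\int_{[\Hilb^n(X|D)]^{\vir}}c_n\bigl(L^{[n]}\bigr)
=M(-q)^{\int_X c_1(L)\,c_3(T_X(-\log D))}.
\]
\par\bigskip
Apart from the projective case without boundary, this formula was known for $\C^4$ and for local curves \cite{CZZ}, \cite{KR}, for products of $\C$ with a toric Calabi-Yau threefold \cite{Liu1}, and for the local surfaces $\mathrm{Tot}(\omega_S(C))\times\C$ \cite{Liu2}. In these works the orientation is either assumed to exist or deduced from the special geometry. We refer to \cite{Ka} for recent results on orientations of more general moduli spaces.
\par\medskip
We then turn to $K$-theory, in the case $D=\emptyset$. Let $\widehat{\oo}^{\vir}$ be the twisted virtual structure sheaf of \cite{OT}. For a vector bundle $F$, put $\widehat\Lambda(F)=\sum_i(-1)^i\Lambda^iF\otimes(\det F)^{-1/2}$. We write $\Exp$ for the plethystic exponential with respect to $q$ and to the characters of $\TT$.
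\par\bigskip
\noindent\textbf{Theorem 2.}
\textit{Assume that $D$ is empty. For the canonical orientations,}
\begin{multline*}
\sum_{n=0}^{\infty}(-q)^n\,\chi\Bigl(X^{[n]},\widehat{\oo}^{\vir}\otimes\widehat\Lambda\bigl(L^{[n]\vee}\bigr)\Bigr)\\
=\Exp\Bigl(\sum_{n=1}^{\infty}q^n\,\chi\bigl(X,(T_X-T_X^{\vee})\otimes(L^{n/2}-L^{-n/2})\bigr)\Bigr).
\end{multline*}
\par\bigskip
For $X=\C^4$ this is Nekrasov's conjecture \cite{Ne}. It was proved by Kool and Rennemo \cite{KR}, and we use their theorem. A compact version was found by wall-crossing in \cite{Bo}. The $K$-theoretic invariants of local fourfolds with smooth boundary are computed in \cite{Kloc}; we do not consider boundaries in $K$-theory.
\par\medskip
Both results follow from Theorem \ref{ThUniv}. For any family of fourfolds with a relative volume form, it expresses the image of the virtual class in the symmetric product as a universal combination of diagonals and Chern classes. For ordinary tautological integrals, universality goes back to \cite{EGL} and \cite{Re}, and for threefolds with their virtual classes it is due to J.~Li \cite{Li}.
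\par\medskip
Our proof replaces $X$ by an auxiliary fourfold, defined near an $n$-tuple of points and varying with this $n$-tuple. This is an algebraic form of a device which Voisin \cite{Vo1} introduced for almost-complex manifolds, and which also appears in \cite{Li}. The auxiliary fourfolds are affine, so they can be realized as zero loci of sections of one vector bundle. Families of complete intersections play a similar part in Voisin's study of universally defined cycles \cite{Vo2}. On the family of all these zero loci, the Euler class argument of Atiyah and Bott \cite{AB} shows that a cycle is determined by its restrictions to the diagonal strata.
\par\medskip
Section \ref{SecVirt} contains the construction of the virtual classes and of the orientations in families. The universal formula is established in Section \ref{SecUniv}, and Theorems 1 and 2 are proved in Section \ref{SecLog}.

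\section{Virtual classes of relative Hilbert schemes}\label{SecVirt}

All schemes and stacks are of finite type over $\C$, and Chow groups have rational coefficients.

\subsection{The obstruction theory}\label{SubObs}

\begin{definition}
A \emph{Calabi-Yau family} is a smooth, separated and representable morphism $\pi\colon\xx\to B$ of relative dimension four, together with a nowhere vanishing relative $4$-form $\Omega$ and a line bundle $L$ on $\xx$. A morphism of families over $B$ is required to be compatible with $\Omega$ and $L$.
\end{definition}

The fibers need not be proper or connected. We denote by $T_\pi$ the relative tangent bundle, and by $\xx^n$, $S^n\xx$ and $\xx^{[n]}$ the fiber power, the symmetric product and the Hilbert scheme, all relative to $B$. We have the quotient map $\sigma\colon\xx^n\to S^n\xx$, the proper Hilbert-Chow map $HC\colon\xx^{[n]}\to S^n\xx$ and the projection $f\colon\xx^{[n]}\to B$.
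\par\medskip
Let $Z\subseteq\xx^{[n]}\times_B\xx$ be the universal subscheme, $\ii$ its ideal sheaf and $p$ the first projection, so that $L^{[n]}=p_*(L_{|Z})$. The trace-free complex $\aaa=\rhom(\ii,\ii)_0$ is perfect and acyclic outside $Z$. Since $Z$ is finite over $\xx^{[n]}$, the complex
\[
\E=\bigl(Rp_*\aaa[1]\bigr)^{\vee}
\]
is perfect. The Atiyah class of $\ii$ gives a morphism $\phi$ from $\E$ to the cotangent complex of $f$ (see \cite{HT}). The trace and the residue give a pairing
\[
Rp_*\aaa\otimes Rp_*\aaa\longrightarrow Rp_*R\Gamma_Z(\oo)\xrightarrow{\ \Omega\ }Rp_*R\Gamma_Z(\omega_p)\longrightarrow\oo[-4],
\]
hence a symmetric morphism $\theta\colon\E^{\vee}[2]\to\E$. These data commute with base change, and only $\theta$ depends on $\Omega$. For a projective fourfold they are the data used in \cite{OT}.
\par\medskip
If $g\colon\xx'\to\xx$ is an \'etale morphism of families, let $U_g\subseteq\xx'^{\,n}$ be the open set of $n$-tuples such that $g(x_i)=g(x_j)$ only when $x_i=x_j$. The map $U_g/\sn\to S^n\xx$ is \'etale. The pullbacks of $\xx^n$ and $\xx^{[n]}$ by this map are $U_g$ and $H_g=HC^{-1}(U_g/\sn)$.

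\begin{lemma}\label{LemEtale}
The restriction of $(\E,\phi,\theta,L^{[n]})$ from $\xx'^{[n]}$ to $H_g$ is the pullback of the corresponding data on $\xx^{[n]}$.
\end{lemma}

\begin{proof}
Over $H_g$, the map $g$ induces an isomorphism between the universal subschemes $Z'$ and $Z$. Thus $Z'$ is open and closed in $g^{-1}(Z)$. If we remove the rest of $g^{-1}(Z)$, we obtain an \'etale neighbourhood of $Z$ on which $g^*\ii=\ii'$. Cohomology with supports in $Z$, Atiyah classes, traces and residues are unchanged by passing to such a neighbourhood.
\end{proof}

A nondegenerate symmetric complex of amplitude $[-2,0]$ determines a quadratic function $\mathfrak q$ on its cone stack, compatibly with base change \cite[\S1]{Pa}. The obstruction theory is \emph{isotropic} if $\mathfrak q$ vanishes on the intrinsic normal cone $\mathfrak C_f$.

\begin{proposition}\label{PropIso}
For any Calabi-Yau family, $(\E,\phi,\theta)$ is an isotropic symmetric obstruction theory for $f$, of amplitude $[-2,0]$ and rank $2n$.
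\end{proposition}

\begin{proof}
Fix a smooth sextic fourfold $(X_0,\Omega_0)$. The statement holds for $X_0$ by \cite[\S4]{OT}, hence for the constant family $B\times X_0$. It is local, so we may assume that $B$ is a scheme and work near a closed point $\xi$ of $\xx^{[n]}$.
\par\medskip
Let $N\ge1$. At a point of $\supp\xi$, choose centered relative \'etale coordinates $w_1,\dots,w_4$ and write $\Omega=u\,dw_1\wedge\dots\wedge dw_4$. If we replace $w_1$ by a truncation of the formal primitive $\int_0^{w_1}u\,dw_1$, we obtain coordinates in which $u\equiv1$ modulo the $N$-th power of the maximal ideal. We do the same at a point of $X_0$ and form the fiber product of the two charts over $B\times\C^4$. Using distinct points of $X_0$ for the points of $\supp\xi$, we get an \'etale neighbourhood $\xx'$ of $\supp\xi$ and an \'etale map $g\colon\xx'\to B\times X_0$, injective on $\supp\xi$, such that
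\[
g^*\Omega_0=(1+h)\,\Omega,\qquad h\ \text{vanishing to order $N$ on}\ \supp\xi.
\]
By Lemma \ref{LemEtale}, the proposition holds near $\xi$ for the form $\theta'$ attached to $(1+h)\Omega$. In particular $\phi$ is an obstruction theory with the stated amplitude and rank.
\par\medskip
Let $H_r$ be the $r$-th infinitesimal neighbourhood of $\xi$ in $\xx^{[n]}$. The restriction of $\aaa$ to $H_r\times_B\xx$ is supported at finitely many closed points, so its endomorphism module has finite length. For $N$ large with respect to $r$, multiplication by $h$ is therefore zero on this complex, and $\theta=\theta'$ over $H_r$. It follows that $\theta$ is nondegenerate at $\xi$ and that $\mathfrak q$ vanishes on $\mathfrak C_f\times_{\xx^{[n]}}H_r$. This holds for all $\xi$ and $r$, so $\mathfrak q$ vanishes on $\mathfrak C_f$ by Krull's intersection theorem.
\end{proof}

\subsection{The canonical orientation}

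Locally, $\E$ has a symmetric resolution $F\to E\to F^{\vee}$, where $E$ is a quadratic bundle of even rank. An orientation amounts to the choice of one of the two families of maximal isotropic subspaces of $E$, whose members are then called positive \cite[\S2]{OT}. Orientations are thus the sections of an \'etale double cover $\mathrm{Or}_n\to\xx^{[n]}$. We orient a direct sum by declaring sums of positive subspaces to be positive. This rule does not depend on the order of the summands.
\par\medskip
For $n=1$ we have $\xx^{[1]}=\xx$. The obstruction bundle is $\Lambda^2T_\pi$, and its quadratic form is a constant multiple of $\Omega(u\wedge v)$. We orient it so that $\Lambda^2W$ is positive for every hyperplane $W$ of $T_\pi$. As $c_1(T_\pi)=0$, its square root Euler class can be computed on the bundle of hyperplanes:
\begin{equation}\label{EqOne}
\sqrt e\,(\Lambda^2T_\pi)=c_3(\Lambda^2W)=c_1(W)c_2(W)-c_3(W)=-c_3(T_\pi).
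\end{equation}
Taking direct sums, we obtain an orientation on the open subset of $\xx^{[n]}$ formed by the reduced subschemes.

\begin{proposition}\label{PropOr}
This orientation extends uniquely to $\xx^{[n]}$. The extension is compatible with base change, with Lemma \ref{LemEtale} and with disjoint unions of families.
\end{proposition}

\begin{proof}
Assume first that $B$ is a scheme, and use the analytic topology. The fibers of $HC$ are products of Hilbert schemes of subschemes of $\C^4$ supported at the origin. These are connected and simply connected \cite[\S2.1]{KR}. Since $HC$ is proper, $\mathrm{Or}_n$ is the pullback of a double cover of $S^n\xx$, and the two covers have the same sections.
\par\medskip
Locally, $S^n\xx$ is isomorphic to $B\times S^n\C^4$. Hence each of its points has arbitrarily small neighbourhoods in which the reduced cycles form a connected dense subset. A section of a double cover over the reduced cycles therefore extends uniquely. The resulting section of $\mathrm{Or}_n$ is algebraic, because its image is a union of connected components.
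\par\medskip
Each compatibility compares two orientations on the inverse image of an open subset of a symmetric product. They agree over the reduced cycles, hence everywhere. The case of a stack $B$ follows by descent.
\end{proof}

We call this orientation \emph{canonical} and use it from now on. Park's square root virtual pullback \cite[\S1 and Appendix A]{Pa} is then a map
\[
\sqrt{f^!}\colon A_*(B)\longrightarrow A_{*+n}(\xx^{[n]}).
\]
It is bivariant: it commutes with projective pushforwards, smooth pullbacks and Gysin pullbacks in $B$. For $B$ integral, we put $[\xx^{[n]}]^{\vir}=\sqrt{f^!}\,[B]$.

\subsection{Cycles on the fiber powers}

Fix two series $a,b\in\Q[[x]]$ with $a(0)=1$, and denote by the same letters the associated multiplicative characteristic classes. We put
\[
\gamma_n=a(\E)\,b(L^{[n]}).
\]
If $B$ is a variety, $\sigma_*$ is an isomorphism from $A_*(\xx^n)^{\sn}$ onto $A_*(S^n\xx)$ (see \cite[Example 1.7.6]{Fu}).

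\begin{definition}\label{DefZ}
The class $z_n\in A_*(\xx^n)$ is the unique $\sn$-invariant class such that
\[
\sigma_*z_n=n!\,HC_*\bigl(\gamma_n\cap[\xx^{[n]}]^{\vir}\bigr).
\]
\end{definition}

\begin{proposition}\label{PropZ}
For families over smooth quasi-projective varieties, the classes $z_n$ have the following properties.
\begin{enumerate}
\item[(i)] They commute with base change.
\item[(ii)] If $g\colon\xx'\to\xx$ is an \'etale morphism of families, the restriction of $z_n(\xx')$ to $U_g$ is the pullback of $z_n(\xx)$.
\item[(iii)] If $\xx=\xx'\sqcup\xx''$ is quasi-projective, the restriction of $z_n(\xx)$ to $\xx'^{\,k}\times_B\xx''^{\,n-k}$ is $\pr_1^*z_k(\xx')\cdot\pr_2^*z_{n-k}(\xx'')$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) A morphism of smooth varieties is a regular embedding followed by a smooth map. The corresponding pullbacks commute with $\sqrt{f^!}$, $HC_*$ and $\sigma_*$.
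\par\medskip
(ii) The intrinsic normal cone commutes with \'etale pullback. We conclude by Lemma \ref{LemEtale} and Proposition \ref{PropOr}.
\par\medskip
(iii) By (i), we may replace $\xx$ by the family $(\xx'\times B)\sqcup(B\times\xx'')$ over $B\times B$. The relevant component of the Hilbert scheme is then $\xx'^{[k]}\times\xx''^{[n-k]}$. Its cone is the product of the two cones, its oriented obstruction theory is the direct sum, and $\gamma_n=\gamma_k\gamma_{n-k}$. Over its image in the symmetric product there are $\binom nk$ copies of $\xx'^{\,k}\times\xx''^{\,n-k}$, which accounts for the factorials.
\par\medskip
It remains to see that $\sqrt e(E'\oplus E'',s'+s'')=\sqrt e(E',s')\sqrt e(E'',s'')$ for the square root Euler classes localized by isotropic sections. This can be tested on an integral scheme. After blowing up, we may assume that each section lies in an isotropic subbundle $K$ of rank at most one. Then $\sqrt e(E,s)=e(K,s)\sqrt e(K^{\perp}/K)$ by \cite[Lemma 4.5]{KP}, the same formula applies to $K'\oplus K''$, and both factors are multiplicative.
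\end{proof}

\section{The universal formula}\label{SecUniv}

\subsection{Statement and linear models}

Let $\Lambda=\Q[[c_2,c_3,c_4,\ell]]$, where $c_i$ has degree $i$ and $\ell$ has degree $1$. An element of $\Lambda$ defines a class on any Calabi-Yau family, by the substitutions $c_i=c_i(T_\pi)$ and $\ell=c_1(L)$. For a partition $P$ of the set $\{1,\dots,n\}$, let $\xx^P$ be the fiber power indexed by the blocks of $P$, and let $\Delta_P\colon\xx^P\to\xx^n$ be the diagonal embedding. Given a sequence $(\Phi_k)_{k\ge1}$ in $\Lambda$, we put
\begin{equation}\label{EqW}
w_n=\sum_P\Delta_{P*}\Bigl(\prod_{I\in P}\pr_I^*\Phi_{|I|}\cap[\xx^P]\Bigr).
\end{equation}
These classes also have properties (i) and (ii) of Proposition \ref{PropZ}.

\begin{theorem}\label{ThUniv}
There exists a sequence $(\Phi_k)_{k\ge1}$ in $\Lambda$, depending only on $a$ and $b$, with the following property. For any Calabi-Yau family over a smooth quasi-projective variety $B$, any $n$ and any section $x\colon B\to\xx^n$, we have $x^*z_n=x^*w_n$ in $A^*(B)$.
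\end{theorem}

If $\xx$ is quasi-projective, we can pull the family back to $\xx^n$ and take the tautological section. The theorem then says that $z_n=w_n$ in $A^*(\xx^n)$.
\par\medskip
We begin with sections whose components do not collide. An $n$-tuple has \emph{type} $P$ if $x_i=x_j$ exactly when $i$ and $j$ lie in the same block of $P$.

\begin{lemma}\label{LemLin}
There exist $\Psi_1,\Psi_2,\dots$ in $\Lambda$ such that, for any quasi-projective family over a smooth quasi-projective variety and any section $x=(x_I)_{I\in P}$ of constant type $P$,
\[
x^*z_n=\prod_{I\in P}x_I^*\Psi_{|I|}.
\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{PropZ} (ii) to the map $\coprod_{I\in P}\xx\to\xx$, lifting $x_I$ to the copy indexed by $I$. By (iii), we are reduced to the case where all the $x_i$ are equal to one section $y$.
\par\medskip
Consider the deformation of $\xx$ to the normal cone of $y(B)$, with parameter $t$. It is smooth over $B\times\mathbb A^1$, the section $y$ and the bundle $L$ extend to it, and $t^{-4}\Omega$ extends to a relative volume form. By (i) and homotopy invariance, $x^*z_n$ takes the same value for $t=1$ and $t=0$. For $t=0$ the family is the vector bundle $y^*T_\pi$, with a translation-invariant volume form, with the pullback of $y^*L$ and with the zero section.
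\par\medskip
Such a family is determined by a principal bundle on $B$ under $\Gamma=SL_4\times\mathbb G_m$. By (i), $x^*z_n$ is a characteristic class of this bundle. By \cite[Theorem 1.3]{To}, its homogeneous components come from $A^*(B\Gamma)=\Q[c_2,c_3,c_4,\ell]$.
\end{proof}

We now define $\Phi_n$ recursively, for the moment in $\Lambda[c_4^{-1}]$, by
\begin{equation}\label{EqPhi}
\Psi_n=\sum_P\ \prod_{I\in P}c_4^{|I|-1}\Phi_{|I|}.
\end{equation}

\subsection{Model families}

Let $N\ge6$ and $m\ge1$. The variety
\[
G=GL_N/(SL_4\times\mathbb G_m\times GL_{N-5})
\]
is smooth and affine. It parametrizes the decompositions $\C^N=\mathcal T\oplus\mathcal L\oplus\mathcal R$, where $\mathcal T$ has rank four and carries a volume form, and $\mathcal L$ has rank one. Let $Y$ be the product of the total space of $\mathcal T$ with $\C^m$. As $Y$ is affine, we can choose a splitting
\[
T_Y=\mathcal T\oplus Q,\qquad Q=T_G\oplus\oo^m,
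\]
where pullbacks are understood. Let $V\subseteq H^0(Y,Q)$ be a finite-dimensional subspace which surjects onto the $1$-jets of sections at any $n$ distinct points. Any finite-dimensional subspace is contained in such a $V$: it suffices to add the products of finitely many generating sections with the polynomials of degree at most $2n$ in a set of generators of $\oo(Y)$.

\begin{definition}
The \emph{model family} associated with $(N,m,V)$ is
\[
\zz=\{(y,s)\in Y\times V\ \text{such that}\ s(y)=0\ \text{and}\ ds_y\colon T_yY\to Q_y\ \text{is onto}\}\longrightarrow V.
\]
Its line bundle is $\mathcal L$. Its volume form is given by the isomorphisms
\[
\det T_{\zz/V}\simeq\det T_Y\otimes\det Q^{-1}\simeq\det\mathcal T\simeq\oo.
\]
\end{definition}

The bundles $T_{\zz/V}$ and $\mathcal T$ have the same Chern classes. Let $\zz^{(k)}\subseteq\zz^k$ be the open set of $k$-tuples of distinct points.

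\begin{lemma}\label{LemChow}
For $k\le n$, the natural map $\Q[c_2,c_3,c_4,\ell]^{\otimes k}\to A^*(\zz^{(k)})$ is bijective in degrees at most $N-5$.
\end{lemma}

\begin{proof}
Let $U$ be the variety of $5$-frames in $\C^N$. Its complement in $\C^{5N}$ has codimension $N-4$, and $Y\to U/\Gamma$ is a composition of affine bundles. Thus $A^*(Y^k)$ agrees with $A^*(B\Gamma^k)$ in degrees at most $N-5$ (see \cite{To}, \cite{EG}). The same holds for the open set $Y^{(k)}$ of distinct points, since the diagonals have codimension $\dim Y>N-5$.
\par\medskip
Let $R\to Y^{(k)}$ parametrize the $k$-tuples of surjections $T_{y_i}Y\to Q_{y_i}$. It is an open subset of a vector bundle, so $A^*(Y^{(k)})\to A^*(R)$ is surjective. The splitting of $T_Y$ gives a section of $R$, so this map is also injective. Finally, by the choice of $V$, the map $\zz^{(k)}\to R$ defined by the derivatives of $s$ is an affine bundle.
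\end{proof}

\begin{proposition}\label{PropModel}
The series $\Phi_n$ belong to $\Lambda$. For a model family, $z_n$ and $w_n$ agree in codimension at most $N-5$.
\end{proposition}

\begin{proof}
We argue by induction on $n$. Let $P_0$ be the partition with one block, and let $w_n'$ be the sum (\ref{EqW}) taken over $P\ne P_0$. It is well defined by the induction hypothesis. Fix $j\le N-5$, and let $\delta$ be the component of codimension $j$ of $z_n-w_n'$.
\par\medskip
The smooth variety $\zz^n$ is stratified by the sets $\zz_P\simeq\zz^{(|P|)}$ of $n$-tuples of type $P$. The normal bundle of $\zz_P$ has Euler class
\[
e_P=\prod_{I\in P}\pr_I^*c_4^{|I|-1}.
\]
The image of $\Delta_{P'}$ contains $\zz_P$ if $P'$ refines $P$, and is disjoint from $\zz_P$ otherwise. For $P\ne P_0$, the self-intersection formula and (\ref{EqPhi}) show that $w_n'$ restricts to $\prod_{I\in P}\pr_I^*\Psi_{|I|}$ on $\zz_P$. So does $z_n$, by Lemma \ref{LemLin} applied after base change to $\zz_P$. Hence $\delta$ restricts to zero on $\zz_P$ for all $P\ne P_0$.
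\par\medskip
Let us add these strata one at a time, by decreasing dimension. At each step we have an open set $O\subseteq\zz^n$ and a closed stratum $i\colon\zz_P\hookrightarrow O$, and we know that $\delta$ vanishes on $O\setminus\zz_P$. Then $\delta_{|O}=i_*\varepsilon$ for some class $\varepsilon$, and $e_P\,\varepsilon=i^*\delta=0$. By Lemma \ref{LemChow}, this is an identity of degree $j$ in a polynomial ring. Therefore $\varepsilon=0$, and $\delta$ vanishes on $O$.
\par\medskip
Thus $\delta$ vanishes outside the small diagonal, and $\delta=\Delta_{P_0*}\varepsilon$ for a class $\varepsilon$ on $\zz$. By Lemma \ref{LemChow}, $\varepsilon$ is a polynomial in $c_2,c_3,c_4,\ell$. We restrict to the small diagonal and use Lemma \ref{LemLin} and (\ref{EqPhi}) once more. We find that $c_4^{n-1}\varepsilon$ is the component of degree $j$ of the series $c_4^{n-1}\Phi_n\in\Lambda$. Model families exist for all $N$, so every component of this series is divisible by $c_4^{n-1}$. Hence $\Phi_n\in\Lambda$, and $\varepsilon$ is the component of $\Phi_n$ of degree $j-4(n-1)$.
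\end{proof}

\subsection{Reduction to the model families}

Two more lemmas are needed for Theorem \ref{ThUniv}.

\begin{lemma}\label{LemEmb}
Let $\xx\to B$ be a Calabi-Yau family with $\xx$ and $B$ smooth and affine. For every large $N$ there exist a model family $\zz\to V$ with parameter $N$, a morphism $B\to V$ and an open immersion of families $\xx\hookrightarrow\zz\times_VB$.
\end{lemma}

\begin{proof}
For large $N$, the bundle $T_\pi\oplus L$ is a direct summand of $\oo^N$. This gives a map $\xx\to G$. Together with the zero section of $\mathcal T$ and a closed embedding of $\xx$ in $\C^m$, it defines a closed embedding $\iota\colon\xx\to Y$ such that $\iota^*\mathcal T\simeq T_\pi$ and $\iota^*\mathcal L\simeq L$.
\par\medskip
Let $\mathcal N$ be the normal bundle of $(\pi,\iota)\colon\xx\hookrightarrow B\times Y$. We have
\[
T_\pi\oplus\mathcal N\simeq\iota^*T_Y\simeq T_\pi\oplus\iota^*Q,
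\]
so $\mathcal N\oplus\oo^N\simeq\iota^*Q\oplus\oo^N$. Embedding $\C^m$ linearly in $\C^{m+N}$ adds $\oo^N$ to both $\mathcal N$ and $Q$. We may therefore assume that there is an isomorphism $\lambda\colon\mathcal N\to\iota^*Q$. It induces a relative volume form on $\xx$, which differs from $\Omega$ by a unit. By rescaling a trivial summand of $\iota^*Q$, we make this unit equal to $1$.
\par\medskip
Let $\mathcal J$ be the ideal of $\xx$ in $B\times Y$. Then $\lambda$ is a section of $\mathcal J/\mathcal J^2\otimes Q$. As $B\times Y$ is affine, it lifts to a section $s$ of $\mathcal J\otimes Q$. By Nakayama's lemma, $\xx$ is open in the zero scheme of $s$. For a suitable $V$, the section $s$ lies in $\oo(B)\otimes V$, and it defines the required map $B\to V$.
\end{proof}

\begin{lemma}\label{LemAff}
Let $\Sigma$ be an affine closed subscheme of a separated algebraic space $\xx$. Then the inclusion of $\Sigma$ factors through an \'etale map $\xx'\to\xx$ with $\xx'$ affine.
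\end{lemma}

\begin{proof}
This is a special case of the existence of affine \'etale neighbourhoods proved in \cite{AHHR}. We recall a direct argument when $\xx$ is quasi-projective. By Jouanolou's lemma \cite{Jo}, there is a torsor $\widetilde\xx\to\xx$ under a vector bundle $F$ whose total space is affine. It is trivial over $\Sigma$, and a trivialization is a section of the pullback of $F$ to $\widetilde\xx_{|\Sigma}$. Extend this section to $\widetilde\xx$. Its zero scheme is affine, contains a copy of $\Sigma$, and is \'etale over $\xx$ along this copy. It remains to invert a function which is equal to $1$ on $\Sigma$ and vanishes on the non-\'etale locus.
\end{proof}

\noindent\textit{Proof of Theorem \ref{ThUniv}.}
By Jouanolou's lemma and homotopy invariance, we may assume that $B$ is affine. The union $\Sigma$ of the sections $x_i(B)$ is finite over $B$, hence affine. Let $g\colon\xx'\to\xx$ be given by Lemma \ref{LemAff}. The section $x$ lifts to $U_g$, so by property (ii) we may assume that $\xx$ is affine. By Lemma \ref{LemEmb} and properties (i) and (ii), $x^*(z_n-w_n)$ is the pullback of $z_n-w_n$ by a map $B\to\zz^n$, where $\zz$ is a model family with $N-5\ge\dim B$. This class vanishes by Proposition \ref{PropModel}.\hfill$\square$

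\section{Logarithmic Calabi-Yau fourfolds}\label{SecLog}

\subsection{Integration on the logarithmic Hilbert scheme}

Let $(X,D)$, $\TT$ and $L$ be as in the introduction. The logarithmic Hilbert scheme is built from a stack $B$ of expansions of $X$ along $D$. We refer to \cite{LW} for smooth $D$, and to \cite{MR}, \cite{Liu2} in general. The stack $B$ depends on $n$ and on a choice of cone structure, which we fix arbitrarily.
\par\medskip
Remove from the universal expansion the singular loci and the boundaries of its fibers. We obtain $\pi\colon\xx\to B$, with an action of $\TT$ and an equivariant contraction map $\rho\colon\xx\to X$. We only use the following features of the construction.
\begin{enumerate}
\item[(a)] $B$ is an Artin fan. It is reduced and has a dense open point, over which $\rho$ identifies the fiber of $\pi$ with $X\setminus D$.
\item[(b)] The map $\pi$ is separated, representable and strict, and $\xx\to X\times B$ is logarithmically \'etale. Hence $\pi$ is smooth and $T_\pi\simeq\rho^*T_X(-\log D)$.
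\item[(c)] $\Hilb^n(X|D)$ is the open substack of stable subschemes in $\xx^{[n]}$. Stability only depends on the underlying cycle. The stable cycles form an open Deligne-Mumford substack $S^n(X|D)$ of $S^n\xx$, which contains $S^n(X\setminus D)$ and is proper over $S^nX$.
\end{enumerate}
By (b), $(\pi,\rho^*\Omega,\rho^*L)$ is a Calabi-Yau family. Proposition \ref{PropOr} thus provides a canonical orientation of $\Hilb^n(X|D)$. The virtual class of \cite{Liu2} is $\sqrt{f^!}\,[B]$, for the symmetric obstruction theory of Section \ref{SubObs}. When $D$ is empty, $B$ is a point and $\xx=X$.

\begin{proposition}\label{PropInt}
For any $a$ and $b$,
\[
\sum_{n=0}^{\infty}q^n\int_{[\Hilb^n(X|D)]^{\vir}}\gamma_n
=\exp\Bigl(\sum_{n=1}^{\infty}\frac{q^n}{n!}\int_X\Phi_n\Bigr),
\]
where $\Phi_n$ is evaluated at $c_i=c_i(T_X(-\log D))$ and $\ell=c_1(L)$.
\end{proposition}

\begin{proof}
We first ignore the torus. Let $\sss\subseteq\xx^n$ be the inverse image of $S^n(X|D)$. It is an integral Deligne-Mumford stack, smooth over $B$ and proper over $X^n$. The rational Chow groups of $\sss$ and $S^n(X|D)$ are those of their coarse spaces, so Definition \ref{DefZ} and formula (\ref{EqW}) give classes $z_n$ and $w_n$ in $A_*(\sss)$. We claim that $\delta=z_n-w_n$ is zero.
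\par\medskip
Choose a projective, surjective and generically finite map $h\colon B'\to\sss$, with $B'$ a smooth quasi-projective variety. We pull the family back to $\sss$ and to $B'$. The classes $z_n-w_n$ of these two families restrict to classes $\delta_{\sss}$ on $\sss\times_B\sss$ and $\delta_{B'}$ on $B'\times_B\sss$. By bivariance,
\[
\delta_{\sss}=\pr_2^*\delta,\qquad(h\times\mathrm{id})_*\,\delta_{B'}=(\deg h)\,\delta_{\sss}.
\]
The diagonal of $\sss$ over $B$ is a regular embedding of codimension $4n$. Its base change by $h\times\mathrm{id}$ is the graph $x$ of $h$, which is a regular embedding of the same codimension. Applying the Gysin map of the diagonal, we get
\[
h_*x^*\delta_{B'}=(\deg h)\,\delta.
\]
The left-hand side vanishes by Theorem \ref{ThUniv}, which proves the claim.
\par\medskip
For a partition $P$, the stack $\Delta_P^{-1}(\sss)$ is closed in $\sss$, hence proper over $X^P$. It is also open in $\xx^P$, hence smooth over $B$. By (a), it contains $(X\setminus D)^P$ as a dense open subset, so its fundamental class is mapped to $[X^P]$. By (b) and the projection formula, the image of $z_n$ in $A_*(X^n)$ is
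\begin{equation}\label{EqPush}
\sum_P\Delta_{P*}\prod_{I\in P}\pr_I^*\Phi_{|I|}.
\end{equation}
\par\medskip
Let $U/\TT$ be an approximation of the classifying space of $\TT$ by a product of projective spaces \cite{EG}. The same argument applies to the family $\xx\times^{\TT}U\to B\times U/\TT$. Thus (\ref{EqPush}) holds in equivariant Chow groups. We integrate it over $X^n$ and obtain
\[
n!\int_{[\Hilb^n(X|D)]^{\vir}}\gamma_n=\sum_P\prod_{I\in P}\int_X\Phi_{|I|}.
\]
The exponential formula for set partitions concludes the proof.
\end{proof}

\subsection{The MacMahon formula}

We take $a=1$ and $b=x$, so that $\gamma_n=c_n(L^{[n]})$. Then $z_n$ has codimension $4n$, and $\Phi_n$ is homogeneous of degree four by (\ref{EqPhi}). Write
\[
\log M(-q)=\sum_{n\ge1}\mu_nq^n,\qquad M(-q)^x=\sum_{n\ge0}m_n(x)q^n.
\]
We have $\mu_1=-1$. For $n\ge1$, the polynomial $m_n$ has degree $n$ and no constant term.
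\par\medskip
We use the following result of Park \cite[Corollary 3.3]{Pa}. Let $X$ be a smooth connected projective fourfold with trivial canonical bundle, and let $L$ be very ample. Then, for either orientation of the connected scheme $X^{[n]}$,
\begin{equation}\label{EqPark}
\int_{[X^{[n]}]^{\vir}}c_n(L^{[n]})=\pm\,m_n\Bigl(\int_X\ell c_3\Bigr).
\end{equation}
By Proposition \ref{PropInt}, Theorem 1 is a consequence of the next statement.

\begin{proposition}
For $a=1$ and $b=x$, we have $\Phi_n=n!\,\mu_n\,\ell c_3$.
\end{proposition}

\begin{proof}
For $n=1$ this follows from (\ref{EqOne}). Let $n\ge2$, assume the result for smaller integers, and write
\[
\Theta=\frac{\Phi_n}{n!}-\mu_n\ell c_3=u_1\ell^4+u_2\ell^2c_2+u_3\ell c_3+u_4c_2^2+u_5c_4.
\]
By Proposition \ref{PropInt}, the left-hand side of (\ref{EqPark}) is $m_n(\int_X\ell c_3)+\int_X\Theta$. Hence $\int_X\Theta$ is either $0$ or $-2m_n(\int_X\ell c_3)$. In particular it vanishes if $c_3(X)=0$.
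\par\medskip
An abelian fourfold gives $u_1=0$. The product of a $K3$ surface and an abelian surface then gives $u_2=0$. The product of two $K3$ surfaces has $c_2^2=2c_4\ne0$, and gives $2u_4+u_5=0$.
\par\medskip
Finally, let $X$ be a sextic with hyperplane class $H$, and let $L=\oo(k)$. We have $c_2=15H^2$, $c_3=-70H^3$, $c_4=435H^4$ and $\int_XH^4=6$, so
\[
\int_X\Theta=-420\,k\,u_3+1350\,u_4+2610\,u_5.
\]
Since $m_n$ has degree at least two, this number differs from $-2m_n(-420k)$ for large $k$. It therefore vanishes for all large $k$. We get $u_3=0$ and $1350u_4+2610u_5=0$, whence $\Theta=0$.
\end{proof}

\begin{remark}
Conjecture 1.12 of \cite{Liu2} uses the insertion $e\bigl(L^{[n]\vee}\otimes e^m\bigr)$, where $e^m$ is the character of an additional torus acting trivially on $X$. This insertion is $(-1)^nc_n\bigl((L\otimes e^{-m})^{[n]}\bigr)$. The conjecture is thus Theorem 1 for the bundle $L\otimes e^{-m}$, with the canonical orientation of $\Hilb^n(X|D)$ multiplied by $(-1)^n$. Its hypothesis, that all the loci $\Hilb^n(X|D)^{\TT}$ are proper, is equivalent to the properness of $X^{\TT}$ by (c).
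\end{remark}

\subsection{Nekrasov's formula}

We now assume that $D$ is empty, and we take
\[
a(x)=\Bigl(\frac{x}{e^{x/2}-e^{-x/2}}\Bigr)^{1/2},\qquad b(x)=e^{x/2}-e^{-x/2}.
\]
We identify the characters of $\TT$ with the exponentials of their weights. The virtual Riemann-Roch and localization theorems \cite[\S\S6--7]{OT} give
\[
\chi\Bigl(X^{[n]},\widehat{\oo}^{\vir}\otimes\widehat\Lambda\bigl(L^{[n]\vee}\bigr)\Bigr)=\int_{[X^{[n]}]^{\vir}}\gamma_n.
\]
Let $Z_X(q)$ be the generating series of these invariants, and let $F_X(q)$ be the argument of $\Exp$ in Theorem 2. We have to show that $Z_X(-q)=\Exp F_X(q)$.
\par\medskip
Consider first $X=\C^4$, with the action of the maximal torus of $SL_4\times\mathbb G_m$, the last factor acting only on the trivial bundle $L$. Let $t_1,\dots,t_4$ be the characters of the cotangent space at the origin, let $y$ be the character of $L^{-1}$, and put $[u]=u^{1/2}-u^{-1/2}$. Since $t_1t_2t_3t_4=1$, we have $[t_1t_2][t_1t_3][t_2t_3]=\sum_i(t_i^{-1}-t_i)$. Summing the geometric series in $q$, we get
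\[
F_{\C^4}(q)=\frac{[t_1t_2][t_1t_3][t_2t_3][y]}{[t_1][t_2][t_3][t_4]\,[y^{1/2}q][y^{1/2}q^{-1}]}\cdot
\]
Let $\vv=\oo^{[n]}$. Kool and Rennemo present $(\C^4)^{[n]}$ inside the noncommutative Hilbert scheme $A$, as the zero locus of an isotropic section of $E=\End(\vv)\otimes\Lambda^2\C^4$. They prove that, for a suitable orientation of $E$, the series defined by this presentation is $\Exp F_{\C^4}(q)$ \cite[Theorem 1.1 and \S4]{KR}. We only have to compare the signs.

\begin{lemma}\label{LemKR}
For the canonical orientations, $Z_{\C^4}(-q)=\Exp F_{\C^4}(q)$.
\end{lemma}

\begin{proof}
The presentation of $\ii$ by the complex $\oo\to\oo_Z$ filters $Rp_*\aaa$, with graded pieces
\[
\vv[-1],\qquad Rp_*\rhom(\oo_Z,\oo_Z),\qquad\vv^{\vee}[-3].
\]
The first piece is isotropic and dual to the last one, and the pairing induced on the middle piece is Serre duality up to sign. The Koszul resolution of $\oo_Z$ identifies the middle piece with the complex $\End(\vv)\otimes\Lambda^{\bullet}\C^4$. The Yoneda product becomes the product of this algebra, and the residue of the trace becomes the matrix trace up to sign. The first differential $\End(\vv)\to\vv\oplus(\End(\vv)\otimes\C^4)$ is injective with cokernel $T_A$. Thus $\E$ is represented by the symmetric complex $T_A\to E\to T_A^{\vee}$ of \cite{KR}, up to the sign of the form.
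\par\medskip
The fixed points of $(\C^4)^{[n]}$ are isolated and reduced \cite{CK}. Their contributions to the localization formula therefore depend only on the oriented symmetric complex. As $(\C^4)^{[n]}$ is connected, the coefficients of $q^n$ in $Z_{\C^4}(-q)$ and $\Exp F_{\C^4}(q)$ agree up to one sign for each $n$.
\par\medskip
To find this sign, we compare the components of degree zero in the weights. For $Z_{\C^4}(-q)$, Theorem 1 gives $M(q)^{\ell c_3/c_4}$. On the other hand $\ch(T-T^{\vee})=c_3+\cdots$, so the lowest component of $F_{\C^4}$ is $(\ell c_3/c_4)\sum_nnq^n$. The component of degree zero of $\Exp F_{\C^4}$ is thus also $M(q)^{\ell c_3/c_4}$. No coefficient of this series vanishes, so all the signs are positive.
\end{proof}

\noindent\textit{Proof of Theorem 2.}
Let $\psi^k$ multiply the components of degree $j$ by $k^j$. On characters, it is the $k$-th Adams operation. Consider the element of $\Lambda[[q]]$ given by
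\[
\Xi(q)=\sum_{n\ge1}q^n\,\td(T)\,\ch(T-T^{\vee})\,\bigl(e^{n\ell/2}-e^{-n\ell/2}\bigr),
\]
where $T$ has rank four and Chern classes $0,c_2,c_3,c_4$. By Riemann-Roch, $F_X=\int_X\Xi$ for every $X$, and in particular $F_{\C^4}=\Xi/c_4$. Proposition \ref{PropInt} for $\C^4$ and Lemma \ref{LemKR} yield
\[
\sum_{n\ge1}\frac{(-q)^n}{n!}\,\Phi_n=c_4\log Z_{\C^4}(-q)=\sum_{k\ge1}\frac1k\,k^{-4}\,\psi^k\Xi(q^k).
\]
Integration over $X$ lowers degrees by four, so $\int_Xk^{-4}\psi^k\Xi=\psi^k\int_X\Xi$. Proposition \ref{PropInt} for $X$ now gives
\[
\log Z_X(-q)=\sum_{k\ge1}\frac1k\,\psi^kF_X(q^k),
\]
which is the required formula.\hfill$\square$

\begin{thebibliography}{99}

\bibitem{AHHR} J. Alper, J. Hall, D. Halpern-Leistner and D. Rydh, \emph{Artin algebraization for pairs with applications to the local structure of stacks and Ferrand pushouts}, Forum Math. Sigma \textbf{12} (2024).

\bibitem{AB} M. F. Atiyah and R. Bott, \emph{The Yang-Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A \textbf{308} (1983).

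\bibitem{Bo} A. Bojko, \emph{Hilbert schemes of points on Calabi-Yau 4-folds via wall-crossing}, Adv. Math. (2024), arXiv:2102.01056.

\bibitem{BKLT} A. Bojko, N. Kuhn, H. Liu and F. Thimm, \emph{Wall-crossing for equivariant DT4 invariants}, arXiv:2608.23515.

\bibitem{CK} Y. Cao and M. Kool, \emph{Zero-dimensional Donaldson-Thomas invariants of Calabi-Yau 4-folds}, Adv. Math. \textbf{338} (2018).

\bibitem{CZZ} Y. Cao, G. Zhao and Z. Zhou, \emph{A degeneration formula of Donaldson-Thomas theory on local Calabi-Yau 4-folds}, arXiv:2402.16103.

\bibitem{EG} D. Edidin and W. Graham, \emph{Equivariant intersection theory}, Invent. Math. \textbf{131} (1998).

\bibitem{EGL} G. Ellingsrud, L. G\"ottsche and M. Lehn, \emph{On the cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom. \textbf{10} (2001).

\bibitem{Fu} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

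\bibitem{HT} D. Huybrechts and R. P. Thomas, \emph{Deformation-obstruction theory for complexes via Atiyah and Kodaira-Spencer classes}, Math. Ann. \textbf{346} (2010).

\bibitem{Jo} J.-P. Jouanolou, \emph{Une suite exacte de Mayer-Vietoris en $K$-th\'eorie alg\'ebrique}, Lecture Notes in Math. \textbf{341}, Springer, 1973.

\bibitem{Ka} I. Karpov, \emph{GW/PT-correspondence for CY 4-folds I: Canonical orientations}, arXiv:2610.02061.

\bibitem{KP} Y.-H. Kiem and H. Park, \emph{Localizing virtual cycles for Donaldson-Thomas invariants of Calabi-Yau 4-folds}, J. Algebraic Geom. \textbf{32} (2023).

\bibitem{KR} M. Kool and J. V. Rennemo, \emph{Proof of a magnificent conjecture}, arXiv:2507.02852.

\bibitem{Kloc} \emph{$K$-theoretic zero-dimensional Donaldson-Thomas invariants for local Calabi-Yau 4-folds}, preprint, arXiv:2612.38950.

\bibitem{Li} J. Li, \emph{Zero dimensional Donaldson-Thomas invariants of threefolds}, Geom. Topol. \textbf{10} (2006).

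\bibitem{LW} J. Li and B. Wu, \emph{Good degeneration of Quot-schemes and coherent systems}, Comm. Anal. Geom. \textbf{23} (2015).

\bibitem{Liu1} X. Liu, \emph{Donaldson-Thomas invariants of $[\C^4/\mathbb Z_r]$}, arXiv:2507.21582.

\bibitem{Liu2} X. Liu, \emph{On logarithmic Donaldson-Thomas invariants for local Calabi-Yau 4-folds}, arXiv:2609.17720.

\bibitem{MR} D. Maulik and D. Ranganathan, \emph{Logarithmic Donaldson-Thomas theory}, Forum Math. Pi \textbf{12} (2024).

\bibitem{Ne} N. Nekrasov, \emph{Magnificent four}, arXiv:1712.08128.

\bibitem{OT} J. Oh and R. P. Thomas, \emph{Counting sheaves on Calabi-Yau 4-folds, I}, Duke Math. J. \textbf{172} (2023).

\bibitem{Pa} H. Park, \emph{Virtual pullbacks in Donaldson-Thomas theory of Calabi-Yau 4-folds}, arXiv:2110.03631.

\bibitem{Re} J. V. Rennemo, \emph{Universal polynomials for tautological integrals on Hilbert schemes}, Geom. Topol. \textbf{21} (2017).

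\bibitem{To} B. Totaro, \emph{The Chow ring of a classifying space}, Proc. Sympos. Pure Math. \textbf{67}, Amer. Math. Soc., 1999.

\bibitem{Vo1} C. Voisin, \emph{On the Hilbert scheme of points of an almost complex fourfold}, Ann. Inst. Fourier \textbf{50} (2000).

\bibitem{Vo2} C. Voisin, \emph{Universally defined cycles I}, arXiv:2408.06893.

\end{thebibliography}

\end{document}
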